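# Dubrovin's conjecture for GKM varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complex projective variety with a torus action having finitely many fixed points and finitely many invariant curves has a full exceptional collection and generically semisimple big quantum cohomology. This establishes the qualitative part of Dubrovin's conjecture for all such varieties, including general hyperplane sections of (co)adjoint varieties in every Lie type. Semisimplicity is proved more generally for all smooth projective varieties with an affine paving.

## 1. Introduction

The qualitative part of Dubrovin's conjecture [Du], extended beyond Fano varieties in [Ba], says that the big quantum cohomology $\mathrm{BQH}(X)$ is generically semisimple if and only if $D^b(X)$ has a full exceptional collection. As in [BBP, IK], generic semisimplicity is meant over the fraction field of the formal parameter ring.

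A *GKM variety* is a smooth complex projective variety with a torus action having finitely many fixed points and finitely many invariant curves.

**Theorem A.** *Every GKM variety has a full exceptional collection.*

**Theorem B.** *Let $X$ be a smooth complex projective variety. If $[X]\in\mathbb Z+(\mathbb L-1)K_0(\mathrm{Var}_{\mathbb C})$, for example if $X$ has an affine paving, then $\mathrm{BQH}(X)$ is generically semisimple. If $\mathbb C^*$ acts on $X$, then $\mathrm{BQH}(X)$ is generically semisimple if and only if this holds for every fixed component.*

**Corollary C.** *The qualitative part of Dubrovin's conjecture holds for every GKM variety. Moreover, every smooth hyperplane section of an adjoint or coadjoint variety has generically semisimple big quantum cohomology.*

The last assertion was conjectured by Benedetti and Perrin [BP]. It follows by deformation invariance, since a general hyperplane section is stable under a maximal torus [BP] and hence is GKM. In simply laced types every smooth hyperplane section is GKM [BBP]. Other GKM varieties include regular semisimple Hessenberg varieties, smooth Schubert and Richardson varieties, general bisymplectic Grassmannians, and wonderful compactifications of adjoint groups.

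**Previous results.**

- Full exceptional collections were constructed on toric varieties by Kawamata [Ka] and on all $G/P$ by Samokhin and van der Kallen [SK].
- Generic semisimplicity for all $G/P$ was proved by Li, Liu, Yu and Zhang [LLYZ], using mirror symmetry for $G/P$.
- For hyperplane sections of (co)adjoint varieties, semisimplicity was known for quadrics, in type $A$, and in the non-simply-laced adjoint cases [BP].
- Benedetti, Billi and Perrin [BBP] added hyperplane sections of $\mathrm{IGr}(2,6)$, where a full exceptional collection is known from [Ku]. They left open the types $D$ and $E$ and the coadjoint types $F_4$ and $C_n$, $n\ge4$.

For convergence and for computations on GKM varieties, see [Mi, HM].

**Method.** Theorem B is a short consequence of the blow-up and projective bundle formulas [Ir2, IK]. The additivity it uses underlies the theory of atoms [KKPY, At].

Theorem A is the main result. Equivariant quantum cohomology for a rank two torus gives a hypersurface in a three-dimensional domain. Near part of the boundary, we use windows [HL, BFK] to attach exceptional objects to its sheets. The Lefschetz theorem for fundamental groups extends them to the whole domain. At the centre they form an exceptional collection on $X$.

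The spectral surface we use is Teleman's Lagrangian [Te]. The idea that semiorthogonal decompositions should follow critical values is prominent in [Du, DKK, HL2]. We do not prove the quantitative parts of Dubrovin's conjecture, and we do not claim that our objects are sheaves.

## 2. Proof of Theorem B

Take curve classes modulo torsion and set the odd deformation parameters to zero. Let $n(X)$ be the generic rank of the trace form of the big quantum product on $H^{\rm ev}(X)$, and put
$$\delta(X)=\dim H^*(X)-n(X)\ge0.$$
Generic semisimplicity means $\delta(X)=0$.

Let $Z\subset X$ be smooth of codimension $r$. Iritani [Ir2, Cor. 1.2] identifies the big quantum ring of $\mathrm{Bl}_ZX$ with the product of that of $X$ and $r-1$ copies of that of $Z$. The identification uses an extension of Novikov rings and a formally invertible change of parameters. Iritani and Koto [IK, Cor. 1.8] likewise identify the ring of a projective bundle of a rank $r$ vector bundle with $r$ copies of the ring of its base.

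These substitutions preserve the ranks of the trace forms. Indeed, by the divisor equation and homogeneity, a nonzero minor for one factor has the form
$$\sum_\beta Q^\beta e^{\tau_2\cdot\beta}P_\beta(\tau_{\ge4}),$$
with polynomials $P_\beta$. By formal invertibility, the substitution is $\tau=\tau^0+x$ with independent variables $x$. It sends $Q^\beta$ to the Novikov monomial of the image of $\beta$ in $X$, or in the base, times a power of the fibre variable. The terms of least ample degree form a finite sum of distinct exponentials $e^{x_2\cdot\beta}$ with nonzero polynomial coefficients. This sum is nonzero.

Therefore
$$\delta(\mathrm{Bl}_ZX)=\delta(X)+(r-1)\delta(Z),\qquad \delta(\mathbb P(N_{Z/X}))=r\delta(Z).$$
By Bittner's presentation [Bi], $\delta$ extends to a group homomorphism $K_0(\mathrm{Var}_{\mathbb C})\to\mathbb Z$. It kills the class of a point. It kills the ideal $(\mathbb L-1)$ because $\delta(X\times\mathbb P^1)=2\delta(X)$.

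For a $\mathbb C^*$-action, the Białynicki-Birula decomposition now gives $\delta(X)=\sum_F\delta(F)$, summed over the fixed components. All terms are nonnegative. ∎

## 3. The spectral surface

From now on $X$ is a connected GKM variety of positive dimension. At each fixed point $p$, the set $\Pi_p$ of tangent weights is pairwise linearly independent. This survives restriction to a generic rank two subtorus, so we assume that the torus $T$ has rank two. For $X=\mathbb P^1$, let $T$ act through a quotient.

Let $M$ be the character lattice, with characters $\chi^m$. A rational Euclidean inner product, extended bilinearly, identifies $M_{\mathbb C}$ with $\operatorname{Lie}T$. Write $D_T$ for the bounded equivariant derived category. The *weights* of an object at $p$ are those of its derived fibre. All Hom spaces include all shifts.

Fix an equivariant ample class $\omega$, with weight $\omega_p$ at $p$. Each $\alpha\in\Pi_p$ is tangent to an invariant $\mathbb P^1$, called an *edge*, joining $p$ to some $p'$. We have
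$$\omega_p-\omega_{p'}=d\alpha,\qquad d>0.$$
The normal bundle of the edge splits equivariantly. Its summands have weights $\beta$ at $p$ and $\beta-n_\beta\alpha$ at $p'$.

Consider small equivariant quantum cohomology with equivariant parameter $\lambda\in M_{\mathbb C}$. Weight curves of $\omega$-degree $j$ by $Q^j$, and put $L=-\log Q$. Away from the weight hyperplanes, the spectrum of this ring has one formal branch for each fixed point.

**Lemma 3.1.** *Fix a ball in $M_{\mathbb C}$. For small $Q$ the product converges over this ball. Its spectrum $\Sigma$ is a reduced surface, finite and flat over the ball. Let $\mathsf e$ be the function $c_1^T(X)$ on $\Sigma$.*

*There are a holomorphic map $S:\Sigma\to M\otimes\mathbb C^*$, meromorphic at $Q=0$, and series $I_p=O(Q)$ with the following properties. Put*
$$W_p=\sum_{\gamma\in\Pi_p}(\gamma\cdot\lambda)(1-\log(\gamma\cdot\lambda))-L\omega_p\cdot\lambda+I_p.$$
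*On the branch $p$, the vector $s=-\nabla W_p$ is a logarithm of $S$, and*
$$\mathsf e=W_p+\lambda\cdot s,\qquad \omega=\omega_p\cdot\lambda+Q\partial_QI_p.$$
*In particular $d\mathsf e=\lambda\cdot ds$.*

*For an edge as above, the coefficient of $Q^j$ in $I_p$ is regular along $\alpha\cdot\lambda=0$ when $j<d$. For $j=d$ its polar part is $\prod_\beta(\beta\cdot\lambda)^{-n_\beta}/(\alpha\cdot\lambda)$.*

*Proof.* We use two known facts about the fundamental solution $\mathsf M$ of the quantum connection.

- Expanded at $z=0$, order by order in the Novikov variables, its restriction to $p$ is $e^{I_p/z}\Psi_p$. Here $\Psi_p$ is a power series in $z$, and $\Psi_p|_{z=0}$ is proportional to the $p$-th character of the quantum ring [Gi].
- For a cocharacter $\mu$ there is a shift operator $\mathbb S_\mu$ on $H_T^*(X)[z]((Q))$ which $\mathsf M$ intertwines with a diagonal operator [Ir1]. After normalising by a power of $Q$, its $p$-entry is $Q^{-\omega_p\cdot\mu}\big(\prod_\gamma(\gamma\cdot\lambda)^{\gamma\cdot\mu}+O(z)\big)e^{-z\partial_\mu}$.

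The Seidel elements $\mathbb S_\mu(1)|_{z=0}$ are the components of $S$. Setting $z=0$ in the intertwining relation gives $s=-\nabla W_p$. By the quantum differential equation, a divisor class takes on the branch $p$ its classical value plus the corresponding Novikov derivative of $I_p$. For $c_1$, homogeneity identifies this derivative with $I_p-\lambda\cdot\nabla I_p$. This proves the formulas.

The series $I_p$ is the coefficient of $z^{-1}$ in $\log J_p$, where $J=\mathsf M1$. Each $Q$-coefficient of $J_p$ is rational in $z$, and its expansion at $z=\infty$ has coefficients polynomial in $\lambda$. By localisation, its poles are at $0$ and at points $-\gamma\cdot\lambda/l$ with $\gamma\in\Pi_p$.

In degrees below $d$ the weight $\alpha$ cannot occur. So the Laurent coefficients at $z=0$ are regular along $a:=\alpha\cdot\lambda=0$. In degree $d$, the weight $\alpha$ occurs only through the edge itself, which contributes
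$$\frac{\prod_\beta(\beta\cdot\lambda)^{-n_\beta}+O(a)}{z(z+a)}.$$
This proves the assertion about poles.

For convergence, work near the real torus $|\lambda_1+i\lambda_2|=2\rho$, $|\lambda_1-i\lambda_2|=\rho$, in orthonormal coordinates. There $|\mu\cdot\lambda|$ is comparable to $|\mu|$ for all real $\mu$. Apply the genus zero localisation formula [LS].

An edge of covering degree $l$ contributes at most $C^l$. A vertex of valence $v$, whose adjacent degrees sum to $l$, contributes at most $C^l l^v\le C'^{\,l}v!$. Summing $\prod v!/|\mathrm{Aut}|$ over decorated trees gives an exponential bound, since planar decorated trees are exponentially many.

So the product converges near this torus for small $Q$. Its simple branches converge too, and hence so do $I_p$ and $S$. In a basis of $H_T^*(X)$, the $Q$-coefficients of the product and of $S$ are polynomial in $\lambda$. As in [LLYZ], the maximum principle extends the bounds to the enclosed polydisc. ∎

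We next perturb the functions on $\Sigma$. For a Laurent polynomial $g(S)$ and a scalar $\epsilon$, replace
$$(\lambda,\mathsf e)\quad\text{by}\quad(1+\epsilon)(\lambda+\nabla_sg,\ \mathsf e+g).$$
This preserves $d\mathsf e=\lambda\cdot ds$.

**Lemma 3.2.** *For fixed $Q$, there are arbitrarily small such perturbations for which $\Sigma$ is a trivial covering near $\lambda=0$, and any two of its sheets either have identical $(S,\mathsf e)$ or have different $\operatorname{Im}\mathsf e$ at $\lambda=0$.*

*Proof.* Let $g$ range over a finite-dimensional space separating points and tangent vectors. The incidence space $\{\lambda+\nabla_sg=0\}$ is an affine bundle over $\Sigma$. By Sard's theorem, a generic $g$ gives a reduced fibre consisting of smooth points of $\Sigma$.

At such a point, the derivative of the value $\mathsf e+g$ with respect to $g$ is evaluation at $S$. If two values agree for all nearby $g$, the two points therefore have the same $(S,\lambda,\mathsf e)$. As $g$ varies they sweep out open subsets of $\Sigma$, so their sheets have identical functions. Finally, a generic $\epsilon$ gives distinct values distinct imaginary parts. ∎

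We take the perturbation to be $O(Q^K)$ with $K$ large. It then does not affect the finitely many $Q$-coefficients used below, and all estimates are uniform in it.

Let $\xi_0\in M_{\mathbb R}$ be a unit vector of rational direction. The fixed components $Z$ of the corresponding one-parameter subgroup are points and edges. Let
$$\mathfrak B=\{|\operatorname{Re}\lambda-\xi_0|<\eta_0,\ |\operatorname{Im}\lambda|<\rho_2\},$$
where $\rho_2$ is arbitrary and $\eta_0$ is small. For weights $\beta$ normal to $Z$, the number $\operatorname{Re}(\beta\cdot\lambda)$ does not vanish on $\mathfrak B$. **We always take arguments of weights in $(-\pi/2,3\pi/2)$.** For a fixed point $p\in Z$, put
$$H_p=\sum_{\beta\text{ normal to }Z\text{ at }p}(\beta\cdot\lambda)(\log(\beta\cdot\lambda)-1).$$

**Lemma 3.3.** *For small $Q$, the surface over $\mathfrak B$ is a disjoint union of pieces $\Sigma_Z$. Each has a generating function $\Phi$, with $s=-\nabla_\lambda\Phi$ and $\mathsf e=\Phi+\lambda\cdot s$.*

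1. *If $Z=p$, then $\Phi=-L\omega_p\cdot\lambda+F$, with $F=-H_p+O(Q)$.*
2. *If $Z$ is an edge, then $\Sigma_Z$ is the locus $\partial_\tau\Phi=0$, with $x_1,x_2$ bounded, where*
$$\Phi=-(L\omega_p+\tau\alpha)\cdot\lambda+F,\qquad F=x_1+b(\lambda)x_2-H_p+O(Q),$$
$$x_1=e^\tau,\qquad x_2=Q^de^{-\tau},\qquad \log b=\frac{H_{p'}-H_p}{\alpha\cdot\lambda}.$$
*The error is $Q$ times a polynomial in $x_1,x_2$ with bounded holomorphic coefficients.*

*Proof.* The decomposition holds at $Q=0$ by localisation, and it persists for small $Q$. Part 1 follows from Lemma 3.1.

For an edge, put $a=\alpha\cdot\lambda$. The corresponding rank two algebra is generated by $\omega$. Its two roots are holomorphic modulo $Q^d$ by Lemma 3.1. Its equation is therefore
$$(\omega-\varpi_p)(\omega-\varpi_{p'})=d^2Q^d\tilde b,$$
with holomorphic $\varpi_p,\varpi_{p'},\tilde b$. The polar part in Lemma 3.1 gives $\tilde b=b$ when $Q=a=0$. By adjusting $\varpi_p,\varpi_{p'}$ at order $Q^d$, we arrange $\tilde b=b$ whenever $Q=0$.

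Put $x_1=(\omega-\varpi_{p'})/d$ and $x_2=(\omega-\varpi_p)/(d\tilde b)$. Then $\Sigma_Z$ is cut out in $\{x_1x_2=Q^d\}\times\mathfrak B$ by
$$P=x_1-bx_2-a+O(Q).$$

The total space over the $Q$-disc is Cohen–Macaulay, with reduced and simply connected special fibre. The map $SQ^{\omega_p}x_1^{-\alpha}$ is invertible for $Q\ne0$ and at the generic points of that fibre. It is therefore invertible everywhere and has a holomorphic logarithm. We choose the logarithm equal to $\nabla H_p$ on the branch $p$ at $Q=0$. It then equals $\nabla H_{p'}-\alpha\log b$ on the other branch.

Let $\Phi_0$ be the stated function without its error term. Substitution on both branches shows that
$$\mathsf e-\lambda\cdot s-\Phi_0,\qquad \partial_\tau\Phi_0,\qquad s+\nabla_\lambda\Phi_0$$
vanish at $Q=0$. They are thus divisible by $Q$.

Extend the first of these to a function $Qr$, with $r$ linear in $x_1$. The form $d(\Phi_0+Qr)+s\cdot d\lambda$ is conormal to $\Sigma_Z$ and divisible by $Q$. Since $(\partial_\tau P,\nabla_\lambda P)$ vanishes nowhere, this form is $Qr'\,dP$ with $r'$ holomorphic. Extend $r'$ in the same way and put $\Phi=\Phi_0+Qr-Qr'P$.

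This function has the required value and derivatives along $\Sigma_Z$. By Rouché's theorem, $\partial_\tau\Phi$ has exactly two zeros in the annulus $|x_1|,|x_2|\le\Lambda$, for any fixed large $\Lambda$ and small $Q$. So it has no other critical points there. ∎

## 4. The front and Stokes systems

Fix a small $Q>0$ and a very large real number $k$. On the covering of $\Sigma$ consisting of all logarithms $s$ of $S$, put
$$y=s-k\lambda,\qquad u=\mathsf e-\tfrac k2\lambda^2.$$
Then $du=\lambda\cdot dy$. We call the points over $y$ *critical points*, the numbers $u$ their *values*, and $\operatorname{Im}u$ their *heights*.

Put $\xi=-\operatorname{Re}y/k$. On $|\lambda|\le4$, both $|\operatorname{Re}s|$ and $|\mathsf e|$ are bounded by a constant $B$ independent of $k$. Hence
$$\operatorname{Re}\lambda=\xi+O(B/k),\qquad \operatorname{Re}u+\tfrac k2|\xi|^2=\tfrac k2|\operatorname{Im}\lambda|^2+O(B).\tag{4.1}$$
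Call $\operatorname{Re}u+k|\xi|^2/2$ the *energy*.

The fibres of $y$ are discrete: on a connected component of a fibre, $\lambda$ is confined to a ball of radius $O(1/k)$, so the component is compact and hence a point.

For $r,\kappa$ close to $1$, put
$$\Omega=\{(y,u):|\xi|<r,\ \operatorname{Re}u<\kappa k\}.$$
By (4.1), the critical points mapping to $\overline\Omega$ have $|\operatorname{Im}\lambda|<2$. Their image is an analytic hypersurface $\Delta$, the *front*. Its intersection with $\overline\Omega$ is compact modulo the translations $y\mapsto y+2\pi im$.

Call $y$ *generic* if it is unramified and any two critical points either lie on sheets with identical $u$ or have different heights. Such $y$ are dense. Indeed, if $u-u'$ is a real constant, then $du=\lambda\cdot dy$ gives $\lambda=\lambda'$ and $s=s'$, and $\mathsf e-\mathsf e'$ is that constant. Continuation to $\lambda=0$ and Lemma 3.2 show that the constant is zero.

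A *strip* is a set
$$R=\{\operatorname{Re}u<c,\ t_1<\operatorname{Im}u<t_2\}.$$
It is *admissible* over $y$ if its closure lies in the domain under consideration and its boundary contains no critical value. A *block of size $l$* is a subcategory generated by $l$ pairwise orthogonal exceptional objects.

**Definition.** A *Stokes system* assigns a triangulated subcategory $\mathcal A(y,R)\subset D_T(X)$ to each admissible pair, subject to three conditions.

- **(S1)** It is locally constant in $(y,R)$, and $\mathcal A(y+2\pi im,R)=\mathcal A(y,R)\otimes\chi^m$.
- **(S2)** If $R$ is cut into admissible lower and upper strips $R^-,R^+$, then their categories generate $\mathcal A(y,R)$, and $\operatorname{Hom}(\mathcal A(y,R^+),\mathcal A(y,R^-))=0$.
- **(S3)** If $y$ is generic and $R$ contains at most one critical value, then $\mathcal A(y,R)$ is a block. Its size is the number of critical points with value in $R$.

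Thus each $\mathcal A(y,R)$ is generated by an exceptional collection, and it increases with $R$.

## 5. A Stokes system near $|\xi|=1$

We first work in a *chart* $|\xi-\xi_0|<\eta$. In this section, $\eta$ and the constants $C$ and $O(1)$ are independent of $L$ and $k$. We choose $L$ large in terms of them, and then choose $k$ large.

### 5.1. Windows

Order the fixed components $Z_j$ of $\xi_0$ by increasing $\xi_0\cdot\omega$. Let $\pi:Z^\pm\to Z$ be the Białynicki-Birula cells tangent to the weights with $\pm\,\xi_0\cdot\beta>0$. Then
$$X_j=Z_1^-\cup\dots\cup Z_j^-$$
is open. Fix $Z=Z_j$. The cell $Z^-$ is closed in $X_j$, and $Z^+\subset X_j$ meets it transversally along $Z$.

For $A\in D_T(Z)$, let $[A]$ be the pushforward of $\pi^*A$ from $Z^-$ to $X_j$. Grade $D_T(Z)$ by the $\xi_0$-weight $n$. Define
$$h^*E=R\pi_*(E|_{Z^+}),\quad h^!E=R\pi_*R\Gamma_Z(E|_{Z^+}),\quad h^\circ E=R\pi_*(E|_{Z^+\setminus Z}).$$
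Each graded piece lies in $D_T(Z)$. There is a triangle $h^!\to h^*\to h^\circ$, and $h^\circ E$ depends only on $E|_{X_{j-1}}$.

In this notation, the window and quantisation theorems [HL, BFK] say:

- An object $K$ supported on $Z^-$ is an iterated extension of the objects $[h_n^*K]$.
- For each $a$, every $G\in D_T(X_{j-1})$ has an extension $G_a$ with $h_n^*G_a=0$ for $n>a$ and $h_n^!G_a=0$ for $n\le a$.
- If $h_n^*E=0$ for $n>a$ and $h_n^!E'=0$ for $n\le a$, restriction to $X_{j-1}$ preserves $\operatorname{Hom}(E,E')$.

These are the usual conditions. The top degree of $h^*E$ is that of $E|_Z$, and the bottom degree of $h^!E$ is that of $E|_Z\otimes\det N_{Z/Z^+}$.

**Lemma 5.1.** *Let $\mathcal P_n^\pm\subset D_T(Z)_n$ be triangulated subcategories with $\operatorname{Hom}([\mathcal P_n^+],[\mathcal P_{n'}^-])=0$ for all $n,n'$. Suppose $\mathcal P_n^+$ is everything for $n\ll0$ and $\mathcal P_n^-$ is everything for $n\gg0$. Call $E$* high *if $h^*E\in\mathcal P^+$ and* low *if $h^!E\in\mathcal P^-$.*

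1. *Restriction to $X_{j-1}$ preserves morphisms from high objects to low objects.*
2. *If there are triangles $A_n^+\to h_n^\circ G\to A_n^-$ with $A_n^\pm\in\mathcal P_n^\pm$, then $G$ has a unique extension that is both high and low. It has $h^*=A^+$ and $h^!=A^-[-1]$.*

*Proof.* Let $E$ be high and $E'$ low. For $a\ll0\ll a'$, the window extensions of their restrictions give triangles
$$E_a\to E\to K,\qquad K'\to E'\to E'_{a'},$$
with $K\in\langle[\mathcal P^+]\rangle$ and $K'\in\langle[\mathcal P^-]\rangle$. Part 1 holds for $(K,K')$ by hypothesis. It holds for the other three pairs by quantisation.

For part 2, the cone $K$ of $G_a\to G_{a'}$ is an iterated extension of the $[h_n^\circ G]$ with $a<n\le a'$. By semiorthogonality it fits into a triangle $K^+\to K\to K^-$, with $K^\pm\in\langle[\mathcal P^\pm]\rangle$. Take the fibre of $G_{a'}\to K^-$. Uniqueness follows from part 1. ∎

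On the objects to which it applies, this extension is an exact fully faithful functor.

### 5.2. Arcs

For $\zeta\in M_{\mathbb C}$ and $w\in M_{\mathbb R}$, put
$$U(\zeta)=-\frac{(\zeta-y)^2}{2k},\qquad \lambda^0=\frac{\zeta-y}k,\qquad \nu=\operatorname{Im}\lambda^0,\qquad U_p(w)=U(L\omega_p+2\pi iw).$$
With $\xi_p=\xi+L\omega_p/k$ and $\nu=(2\pi w-\operatorname{Im}y)/k$, we have
$$\operatorname{Re}U_p=\tfrac k2(|\nu|^2-|\xi_p|^2),\qquad \operatorname{Im}U_p=-k\,\xi_p\cdot\nu.\tag{5.1}$$

For $m\in M$, eliminate $\lambda$ at its critical point in $\Phi+k\lambda^2/2+(y-2\pi im)\cdot\lambda$. The implicit function theorem gives a function
$$f=U(\zeta)+F(x_1,x_2,\lambda^0)+O(1/k).\tag{5.2}$$

If $Z=p$, then $\zeta=L\omega_p+2\pi im$, and the numbers $f(m)$ are the critical values coming from $\Sigma_Z$.

If $Z$ is an edge, then $\zeta=L\omega_p+\tau\alpha+2\pi im$. The conditions $|x_1|,|x_2|\le\Lambda$ define a vertical *ribbon* in the $\tau$-plane for each class in $M/\mathbb Z\alpha$. The critical points and values of $f$ on these ribbons are exactly those coming from $\Sigma_Z$.

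Take $\Lambda$ large. On the two sides of a ribbon, $df$ is then close to $dx_1$ and to $d(bx_2)$ respectively. The descending gradient flow of $\operatorname{Re}f$ preserves $\operatorname{Im}f$ and is tangent to the boundary only from outside. It exits through intervals, which we call *ends*. We label them as follows:

- The end around $\operatorname{Im}\tau=\pi+2\pi l$ has label $(p,m+l\alpha)$.
- The end around $\operatorname{Im}(\log b-\tau)=\pi+2\pi l$ has label $(p',m-l\alpha)$.

On the end $(q,w)$ we have $f=U_q(w)+O(1)$. Along every end, $\operatorname{Im}f$ increases clockwise.

An *arc* is a path in a ribbon joining two ends. We use the standard type $A$ description of equivariant sheaves on $\mathbb P^1$. It follows from the equivariant Beilinson collection, whose quiver is a union of infinite zigzags.

An arc from $(p,w)$ to $(p',w')$ represents the line bundle with these weights. An arc with both ends on one side represents the indecomposable torsion sheaf with those two weights, or zero if the ends coincide. We use three properties:

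- Every object is a direct sum of shifts of arcs.
- A chain of arcs generates the arc joining its extreme ends.
- A morphism $A\to A'$ can be nonzero only if the arcs meet, or share an end at which $A'$ arrives clockwise after $A$.

When $Z$ is a point, we regard each $m\in M$ as an arc, in a ribbon of its own, representing $\chi^m$.

The *band* consists of the degrees $n$ for which $|\xi_0\cdot\nu|\le4$. We use arcs in a bounded range $|\nu|<\rho_1$, supplied by Lemma 5.3. We take $\rho_2$ large enough that $f$ is also defined on all their translates used below. For $V\subset\mathbb C$, let $\mathcal P(V)\subset D_T(Z)$ be generated by the arcs in this range that lie in $f^{-1}(V)$.

**Lemma 5.2.**

1. *For an admissible strip $R$, the category $\mathcal P(R)$ is generated by arcs in the descending trajectories of critical points with values in $R$. It is locally constant in $(y,R)$.*
2. *Let $A,A'$ be arcs in the band, with $\operatorname{Im}f\ge t$ on $A$ and $\operatorname{Im}f\le t$ on $A'$. If they lie in the same ribbon, assume that the inequalities are strict. Then $\operatorname{Hom}([A],[A'])=0$.*

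*Proof.* The descending flow preserves $f^{-1}(R)$. By (5.1) and (5.2), it increases $|\nu|$ by at most $o(1)$ as $k\to\infty$. It deforms any arc into a chain of descending trajectories and pieces of ends. In particular, slightly enlarging or shrinking $R$ does not change $\mathcal P(R)$. Continuity of $f$ then gives local constancy.

For part 2, use the Koszul filtration and the filtration of functions on $Z^-$ by order of vanishing along $Z$. They express $R\!\operatorname{Hom}([A],[A'])$ through shifts of $R\!\operatorname{Hom}_Z(A,A'\otimes\mathcal L)$. Here $\mathcal L$ is a product of $l\ge0$ summands of $N_{Z/Z^+}\oplus N_{Z/Z^-}^\vee$. All these summands have positive degree. The case $l=0$ follows from the clockwise rule.

Suppose $l>0$. Let $\mu,\mu'$ be the weights of $\mathcal L$ at $p,p'$. Represent $A'\otimes\mathcal L$ by translating $\zeta$ by $2\pi i\mu$ on the $p$-side and by $2\pi i\mu'$ on the other side. Interpolate in the middle, where $|x_1|,|x_2|\le Q^{d/3}$.

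This decreases $\operatorname{Im}U$ by at least a fixed positive multiple of $l$. It changes the other terms of (5.2) by $O(Q^{1/3}+l/k)$. Sliding the endpoints back into the ends costs another $O(l/k)$. The translated arc therefore lies in $\{\operatorname{Im}f<t\}$, and the case $l=0$ applies. For a point, only the translation is needed. ∎

For a level $t$, put $\mathcal P^\pm=\mathcal P(\{\pm(\operatorname{Im}u-t)>0\})$ in the band. In smaller degrees let $\mathcal P^+$ be everything and $\mathcal P^-$ be zero. In larger degrees do the reverse.

By Lemma 5.2 and the positivity of the bundles $\mathcal L$, Lemma 5.1 applies. Denote its extension functor by $\operatorname{ext}_t$.

### 5.3. The main estimate

Fix $c<\kappa k$ and $t$. Consider objects whose weights $w$ at every fixed point $q$ satisfy
$$|\operatorname{Im}U_q(w)-t|\le C,\qquad \operatorname{Re}U_q(w)\le c+C.\tag{5.3}$$
Such weights have $|\nu|<2$.

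**Lemma 5.3.** *There are $c_0>0$ and $\rho_1$, depending only on $\xi_0$ and the weight data of $X$, with the following property. Suppose $G\in D_T(X_{j-1})$ satisfies (5.3). In the band, the arcs representing $h^\circ G$ can be drawn within $|\nu|<\rho_1-1$ so that, for any fixed $C'$,*
$$\operatorname{Re}f\le c-c_0L\quad\text{wherever}\quad|\operatorname{Im}f-t|\le C'.\tag{5.4}$$

*Proof.* **Step 1: edges.** Let $p\in Z$ be fixed. The fibre $Z_p^+$ is a representation, with weights $\beta_1,\dots,\beta_l$ ordered by slope. Its $i$-th axis lies in an edge joining $p$ to a point $q_i\in X_{j-1}$. Call $w+\mathbb R\beta_i$ an *edge line* if $w$ is a weight of $G$ at $q_i$.

Let $w'=w+\theta\beta_i$ be the point of this line with $\operatorname{Im}U_p(w')=t$. Since $U$ is quadratic,
$$U_p(w')-U_{q_i}(w)=-(Ld_i+2\pi i\theta)z,$$
where $z=\beta_i\cdot\lambda^0$ is evaluated at the midpoint. The number $z$ is bounded, and its real part has a positive lower bound.

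The imaginary part of the left side is $O(1)$. Multiplying by $\bar z$ and taking real parts gives
$$\operatorname{Re}\big(U_p(w')-U_{q_i}(w)\big)=-Ld_i\frac{|z|^2}{\operatorname{Re}z}+O(1).$$
So, for a suitable $c_0$, every edge line meets the segment
$$K_p=\{w\in M_{\mathbb R}:\operatorname{Im}U_p(w)=t,\ \operatorname{Re}U_p(w)\le c-2c_0L\}.$$

**Step 2: weights.** The fibre of $h^\circ G$ at $p$ is $R\Gamma(Z_p^+\setminus0,G)$. Filter it by local cohomology along the strata
$$z_1=\dots=z_{i-1}=0,\qquad z_i\ne0.$$
By semicontinuity along the $i$-th edge and graded Nakayama, the $i$-th term has weights in the sets
$$w+\mathbb Z\beta_i+\sum_{a<i}\mathbb N\beta_a-\sum_{a>i}\mathbb N\beta_a,$$
where $w$ is a weight of $G$ at $q_i$. Each such set lies on one side of its oriented edge line, and the side is the same for all $i$. Reversing the order of the coordinates gives the opposite side.

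Thus every weight $w_0$ of $h^\circ G$ at $p$ lies between two edge lines on its own level of $\operatorname{Im}U_p$. The edge lines are uniformly transverse to these levels. By convexity,
$$\operatorname{dist}(w_0,K_p)\le C_0\,|\operatorname{Im}U_p(w_0)-t|.\tag{5.5}$$
For small $\eta$, this bounds $|\nu|$ in the band. It also proves the lemma when $Z$ is a point.

**Step 3: drawing the arcs.** Let $x$ be the component of $k\nu$ perpendicular to $\xi$. From each end, run along the side of the ribbon to $x=0$. If the ends lie on opposite sides, cross the ribbon there.

Let $w_p^*$ be the point with $x=0$ and $\operatorname{Im}U_p=t$. By (5.1), $\operatorname{Re}U_p(w_p^*)$ exceeds the minimum on this level by $O(L^2/k)$.

Consider the side path starting at $(p,w_0)$. Put $D=|\operatorname{Im}U_p(w_0)-t|$, and choose $w_1\in K_p$ with $|w_0-w_1|\le C_0D$. Along this path $\operatorname{Im}U_p$ changes at rate $O(\eta)$, because $\alpha\cdot\xi_0=0$.

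If $D$ is large, the path must therefore pass $x(w_1)$ before it can reach $|\operatorname{Im}U_p-t|=O(1)$. If $D$ is bounded, it starts within $O(1)$ of $w_1$. In both cases, every point of the path with $|\operatorname{Im}f-t|\le C'$ is within $O(1)$ of the segment $[w_p^*,w_1]$. Convexity gives $\operatorname{Re}f\le c-2c_0L+O(1)$ there.

On the crossing path, $\alpha\cdot\lambda^0=O(\eta)$, so $U$ varies by $O(\eta L+1)$. If this path meets $|\operatorname{Im}f-t|\le C'$, its endpoint is within $O(\eta L+1)$ of $w_p^*$. Hence $\operatorname{Re}f\le c-2c_0L+O(\eta L+1)$ along it. Taking $\eta$ small and then $L$ large proves (5.4). ∎

### 5.4. Construction in a chart

Let $R$ be an admissible strip of width $t_2-t_1\le1$. Set $\mathcal A_0(R)=0$ and
$$\mathcal A_j(R)=\big\langle\,[\mathcal P(R)],\ \operatorname{ext}_t\mathcal A_{j-1}(R)\,\big\rangle\subset D_T(X_j).\tag{5.6}$$
Here the brackets denote the generated subcategory, and $t\in[t_1,t_2]$ is not a critical height. We check the following statements by induction on $j$.

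**The extension exists.** Let $G\in\mathcal A_{j-1}(R)$. Cut the arcs of Lemma 5.3 where they cross $\operatorname{Im}f=t$. Prolong both pieces along the descending trajectory to an end, and push them slightly off the level $t$. This writes each arc as a chain of arcs in $\mathcal P^+$ and $\mathcal P^-$. So Lemma 5.1 applies, with $A^\pm$ generated by these pieces.

**Objects of $\mathcal A_j(R)$ satisfy (5.3)**, with $C$ depending on $j$. For $[\mathcal P(R)]$ this follows from the values of $f$ on the ends.

By the Koszul resolution on $Z_p^+$, every weight of $\operatorname{ext}_tG$ at $p$ is within $O(1)$ of a weight of $A^+$, and also of a weight of $A^-$. It therefore has $|\operatorname{Im}U_p-t|=O(1)$. The nearby weight of $A^+$ labels either an original end or the end of a descending trajectory from a cut. In both cases (5.4) gives the bound on the real part.

Near the edges of the band, $|\operatorname{Im}f-t|>k$ with the expected sign. So the exact position of the band plays no role.

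**The category is independent of $t$.** Cut at two levels. By (5.4), the middle pieces lie in the part of $R$ with $\operatorname{Re}u\le c-c_0L$. The two extensions therefore differ by an object of $\langle[\mathcal P(R)]\rangle$. It also follows that objects of $\mathcal A_j(R)$ are high at level $t_1$ and low at level $t_2$. If necessary, move these levels slightly to make them regular.

**(S1) holds.** The category $\mathcal P(R)$ is locally constant. The finitely many arcs defining the extensions of a set of generators stay on their sides of the level $t$ when $y$ moves slightly. By uniqueness, these extensions are locally constant. Equivariance under $M$ is built into the labels.

**(S2) holds.** For generation, take $t$ to be the dividing level and use Lemma 5.2(1). For any two strips, one above the other, Lemma 5.1(1) reduces the required vanishing to $X_{j-1}$.

**(S3) holds.** At generic $y$, each critical point gives one arc, its descending thimble. The two ends of a thimble are distinct because $\operatorname{Im}f$ is monotone on each end. Thimbles with the same value in one ribbon are disjoint and have distinct ends. Together with Lemma 5.2, this shows that $[\mathcal P(R)]$ generates a block of the right size.

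Take $R$ thin, with $c$ just beyond its critical value. The middle pieces above then lie over a strip without critical values, so they represent zero. Hence $\operatorname{ext}_{t_1}G=\operatorname{ext}_{t_2}G$. By Lemma 5.1(1), this object is orthogonal to $[\mathcal P(R)]$ in both directions.

Taking the last $j$ and stacking thin strips gives a Stokes system in the chart.

### 5.5. Gluing the charts

Choose disjoint charts around the finitely many *wall* directions, those orthogonal to a tangent weight. Cover the rest of the unit circle by finitely many *chamber* charts staying away from the walls. This is possible because the constants above are uniform on compact subsets of a chamber. We choose $L$ and $k$ after these charts.

It suffices to compare a chamber chart with another chart at a generic $y$, for a very thin strip $R$ containing one critical value.

First we characterise $\mathcal A(R)$ in the chamber chart. Suppose $E$ satisfies (5.3), and is high at level $t_1$ and low at level $t_2$ at every fixed point. We claim that $E\in\mathcal A(R)$.

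Let $Z_j^-$ be the first cell meeting its support. Then $E|_{X_j}$ lies in $\langle[\mathcal P(R)]\rangle$. Extend it by $\operatorname{ext}_{t_2}$ to $E'\in\mathcal A(R)$. By Lemma 5.1(1), the identity on $X_j$ extends to a map $E'\to E$. Its cone satisfies the same conditions and vanishes on $X_j$. Induction proves the claim.

Given (5.3), the high and low conditions need only be checked on weights with $|\nu|\le3$. The remaining weights lie far along the cones of positive or negative tangent weights, where the inequalities are automatic. So the conditions do not depend on $\xi_0$ within a chamber.

It remains to verify them for objects from a wall chart. Label each fixed edge so that $\alpha\cdot\xi<0$. Near a critical point, $f$ is close to the phase $e^\tau-a\tau$ of the Gamma integral, or its analogue on the other side. For $\operatorname{Re}a\ne0$, its thimbles have the same ends as for real $a$ of the same sign, since there are no saddle connections.

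With our convention on arguments, this gives:

- The critical point with chamber label $(p',m)$ has a Hankel contour as thimble. It represents $\mathcal O_{p'}\otimes\chi^m$.
- The critical point with chamber label $(p,m)$ has a thimble running from the end $(p,m)$ across the ribbon. It represents a line bundle $\mathcal L$, of weight $w'$ at $p'$, say.

There are nonzero morphisms
$$\mathcal O_{p'}\otimes\chi^{w'-\alpha}\to\mathcal L[1],\qquad \mathcal L\to\mathcal O_{p'}\otimes\chi^{w'}.$$
By the clockwise rule, the height of $(p,m)$ lies between those of $(p',w'-\alpha)$ and $(p',w')$. Heights at $p'$ increase in the direction $\alpha$.

Hence the weights $w'+l\alpha$, $l\ge0$, of $R\Gamma(Z\setminus p,\mathcal L)$ are at least as high as $(p,m)$. The weights $w'-l\alpha$, $l\ge1$, of $R\Gamma_{p'}(\mathcal L)$ are at most as high.

At $p$, the chamber functors are the fibres of the wall functors $h^*,h^!$. At $p'$, they are $R\Gamma(Z\setminus p,h^*)$ and $R\Gamma_{p'}h^!$. Arcs on one side of a level flow to chains of thimbles on that side. So high and low in the wall chart imply high and low in the chamber chart.

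In all cases one block is contained in the other. They have the same size, so they are equal. We have constructed a Stokes system on a collar $\big||\xi|-1\big|<\eta$, $\operatorname{Re}u<\kappa k$.

## 6. Extension to the interior

Write $\mathcal A(y;\epsilon)$ for the category attached to all critical values of energy less than $\epsilon$.

**Proposition 6.1.** *There is a Stokes system on the part of $\Omega$ of energy less than $k/2$ which agrees with that of §5 for $|\xi|$ close to $r$. If $\operatorname{Im}y=\operatorname{Im}y'$, then*
$$\mathcal A(y;\epsilon)\subset\mathcal A(y';\epsilon+3B)\tag{6.1}$$
*whenever both sides are defined.*

*Proof.* **Step 1: from categories to a group.** Let $i$ be the zero section of the total space of $K_X$. For exceptional $E\in D_T(X)$, the object $i_*E$ is spherical of dimension $\dim X+1$. Its twist [ST] permutes the isomorphism classes of equivariant objects supported on $X$.

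If $\mathcal A$ is generated by an exceptional collection, let $\mathrm{Tw}_{\mathcal A}$ be the ordered product of these permutations. The octahedral axiom and Serre duality give
$$\mathrm{Tw}_{\mathcal A}(G)=\operatorname{Cone}(i_*\mathrm{pr}_{\mathcal A}\,i^!G\to G),$$
where $\mathrm{pr}_{\mathcal A}$ is right adjoint to the inclusion. So this permutation depends only on $\mathcal A$, and it is multiplicative for semiorthogonal decompositions.

A block is determined by its twist. Indeed, suppose $\mathrm{Tw}_{\mathcal E}=\mathrm{Tw}_{\mathcal E'}$, and let $E\in\mathcal E$ be exceptional. There is a triangle
$$i_*E'\to i_*E\to i_*E[-\dim X]$$
with $E'\in\mathcal E'$. The second map vanishes because $i_*E$ has no negative self-extensions. Projecting to $X$ shows that $E$ is a summand of $E'$.

**Step 2: a local system.** On $\Omega$, put
$$g=\frac{e^{-\operatorname{Re}u/k}-e^{-\kappa}}{r^2-|\xi|^2},\qquad \Omega_\theta=\{g>\theta\}.$$
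For large $\theta$, every point of $\Omega_\theta$ lies in the collar or to the left of the whole front. We have a Stokes system on $\Omega_\theta$, taking it to be zero in the latter region.

Cover $\Omega_\theta\setminus\Delta$ by small product boxes. For each box, choose a height whose leftward ray avoids $\Delta$ over the whole box. On an overlap, use as transition function the twist of the strip between the two rays, or its inverse, according to their order.

By (S1) and (S2), this is a locally constant cocycle. It defines a representation of $\pi_1(\Omega_\theta\setminus\Delta)$, based far to the left. The boundary of an admissible strip $R$ has monodromy $\mathrm{Tw}_{\mathcal A(y,R)}$.

**Step 3: the Lefschetz theorem.** We claim that
$$\pi_1(\Omega_\theta\setminus\Delta)\xrightarrow{\ \sim\ }\pi_1(\Omega\setminus\Delta).\tag{6.2}$$

We use the following result of stratified Morse theory [GM, Part I, Ch. 10, and Part II, Ch. 4]. Let $\Delta$ be a Whitney stratified hypersurface in a complex $n$-manifold, and let $g$ be a proper, strictly plurisubharmonic stratified Morse function. When $\theta$ decreases through a critical value, $\{g>\theta\}\setminus\Delta$ changes by attaching cells of dimension at least $n$.

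On a stratum of dimension $a$, the Levi form contributes at least $a$ to this dimension. The local Lefschetz theorem [HaL] contributes $n-a$.

The level sets of our function $g$ are defined by
$$e^{-\operatorname{Re}u/k}-e^{-\kappa}+\theta(|\xi|^2-r^2),$$
which is strictly plurisubharmonic for $\theta>0$. On compact sets, a convex increasing function of $g$ is therefore strictly plurisubharmonic, and it can be perturbed to a Morse function.

Modulo $2\pi iM$, the only failure of properness on $\Delta$ is at the corner $|\xi|=r$, $\operatorname{Re}u=\kappa k$. Choose $(r,\kappa)$ to be a regular value of $(|\xi|,\operatorname{Re}u/k)$ on every stratum. By Thom's isotopy lemma, the stratification is a product over these two coordinates near the corner, so no change of topology occurs there. For large $|\operatorname{Im}u|$ there is no front and no critical point.

Since $n=3$ and the sets $\Omega_\theta$ exhaust $\Omega$, we obtain (6.2). The representation thus extends uniquely to $\Omega\setminus\Delta$. By uniqueness it remains $M$-equivariant.

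**Step 4: back to categories.** Consider the critical values in a left half-plane over a generic $y$. Choose a distinguished system of paths from the far left to these values. Call the half-plane *good* if the resulting monodromies are twists of a semiorthogonal sequence of blocks of the correct sizes.

A Hurwitz move replaces two adjacent blocks by a mutation, because twists are multiplicative. So goodness does not depend on the paths. By Step 1, the blocks are uniquely determined by the paths. Half-planes contained in $\Omega_\theta$ are good.

Along a segment with $\operatorname{Im}y$ constant, a critical value satisfies
$$d\big(\operatorname{Re}u+\tfrac k2|\xi|^2\big)=-\operatorname{Re}s\cdot d\xi.$$
Perturb the segment to avoid ramification and collisions of distinct sheets, which occur along complex curves. Lower the energy cutoff at a uniform rate, by $3B$ in total. Then no critical value enters the half-plane.

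Goodness is therefore preserved, and the generated category can only shrink. Starting from the collar, we conclude that all half-planes of energy less than $k/2$ over generic $y$ are good. We also obtain (6.1).

For generic $y$, use horizontal paths, and let $\mathcal A(y,R)$ be generated by the blocks with values in $R$. If no value crosses $\partial R$ as $y$ moves, these blocks change only by mutations among themselves. The definition therefore extends to all admissible pairs and satisfies (S1)–(S3). ∎

## 7. Proof of Theorem A

Here $Q$ is fixed, constants may depend on $Q$, and $k$ is sufficiently large. We consider bounded $\operatorname{Re}y$ and bounded energy. By (4.1), the relevant critical points have $\lambda=O(k^{-1/2})$.

They therefore lie on the sheets of Lemma 3.2. Let $(s_i(\lambda),\mathsf e_i(\lambda))$, $1\le i\le N$, represent the distinct sheets, ordered by increasing $\operatorname{Im}\mathsf e_i(0)$. The critical values of sheet $i$ have heights $\operatorname{Im}\mathsf e_i(0)+o(1)$. So different sheets occupy disjoint horizontal strips.

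Fix $i$ and write $y=s_i(0)+2\pi\sqrt{-1}\,v$. Solving $y=s_i(\lambda)+2\pi\sqrt{-1}\,m-k\lambda$ and using $du=\lambda\cdot dy$, we find the critical values
$$u_m=\mathsf e_i(0)+\frac{2\pi^2}k\varphi(m-v),\qquad m\in M,$$
where $\varphi(0)=0$, $\nabla\varphi(0)=0$ and $\operatorname{Hess}\varphi=2\,\mathrm{Id}+O(1/k)$.

For $|m|,|m'|,|v|=O(\sqrt k)$, it follows that
$$\varphi(m'-v)-\varphi(m-v)=(m'-m)\cdot(m'+m-2v)+o(|m'-m|).\tag{7.1}$$
The $v$-derivative of the error is $O(|m'-m|/k)$.

Put $\rho_v(m)=\operatorname{Re}\varphi(m-v)$. Let $\mathcal A_i(v,\rho)$ be the category of the $i$-th strip, cut off so as to contain the $u_m$ with $\rho_v(m)<\rho$. Define the block
$$\mathcal E_i=\mathcal A_i(0,1/2).$$
By (S1), $\mathcal A_i(m,1/2)=\mathcal E_i\chi^m$.

By (6.1), $\mathcal E_i$ lies in a category of bounded energy over the collar. By (5.1) and (5.3), its weights are $O(\sqrt k)$. Localisation on the Białynicki-Birula cells then gives a constant $C_1$ such that
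$$\operatorname{Hom}(\mathcal E_i,\mathcal E_j\chi^m)=0\quad\text{for }|m|>C_1\sqrt k.\tag{7.2}$$

**Step 1. The category $\mathcal A_i(v,\rho)$ is generated by the $\mathcal E_i\chi^m$ with $\rho_v(m)<\rho$.**

It suffices to prove, for generic $v$ and each $m$, that
$$\mathcal A_i(v,\rho_v(m)+0)=\big\langle\mathcal A_i(v,\rho_v(m)-0),\ \mathcal E_i\chi^m\big\rangle.$$
This holds at $v=m$. Move from $m$ to the given $v$ along a small generic perturbation of the straight segment.

By (7.1), each function $\rho_v(m')-\rho_v(m)$ has negative derivative at its zeros along this path. So other points can enter the set below $m$ but cannot leave it. By (7.1) again, we can arrange that the heights in the strip are distinct at these moments. Both sides of the asserted equality then acquire the blocks of the entering points. The equality persists.

**Step 2. We have $\operatorname{Hom}(\mathcal E_i,\mathcal E_i\chi^m)=0$ for $m\ne0$.**

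Suppose not, and take a counterexample with $|m|$ minimal. By (7.2), $|m|=O(\sqrt k)$. Using (7.1), choose $v$ with
$$\operatorname{Re}v=m/2+o(1),\qquad \operatorname{Im}v=m/|m|,\qquad \rho_v(0)=\rho_v(m).$$
Then $u_0$ is higher than $u_m$. Put $\Gamma=\{x\in M:\rho_v(x)\le\rho_v(0)\}$.

For $x\in\Gamma\setminus\{0,m\}$, apply (7.1) relative to both $0$ and $m$. This gives
$$|x|^2+|x-m|^2\le|m|^2+o(\min(|x|,|x-m|)).$$
So $|x|<|m|$ and $|x-m|<|m|$. By minimality and Step 1, the category attached to $\Gamma$ is an orthogonal direct sum $\mathcal B\oplus\mathcal C$, where
$$\mathcal B=\langle\mathcal E_i\chi^x:x\in\Gamma\setminus\{0,m\}\rangle,\qquad \mathcal C=\langle\mathcal E_i,\mathcal E_i\chi^m\rangle.$$

Cut the strip horizontally between $u_m$ and $u_0$. This gives a semiorthogonal decomposition $\langle\mathcal A^-,\mathcal A^+\rangle$, which induces a decomposition $\mathcal C=\langle\mathcal C^-,\mathcal C^+\rangle$.

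Moving $\operatorname{Re}v$ slightly in the direction $m$ makes $0$ the unique maximum of $\rho_v$ on $\Gamma$. By Step 1, $\mathcal A^-\subset\mathcal B\oplus\mathcal E_i\chi^m$. Moving in the opposite direction gives $\mathcal A^+\subset\mathcal B\oplus\mathcal E_i$. Thus
$$\mathcal C^-\subset\mathcal E_i\chi^m,\qquad \mathcal C^+\subset\mathcal E_i.$$

By (S2) and (S3), the rank of $K_0(\mathcal B\oplus\mathcal C)$ is $|\Gamma|$ times the size of $\mathcal E_i$. So the generators from Step 1 are independent in $K_0$, and both inclusions are equalities. Semiorthogonality now gives $\operatorname{Hom}(\mathcal E_i,\mathcal E_i\chi^m)=0$, a contradiction.

**Step 3. We have $\operatorname{Hom}(\mathcal E_j,\mathcal E_i\chi^m)=0$ for $j>i$ and all $m$.**

Take $y=0$ and a large energy cutoff independent of $k$. By Step 1, the category of each strip $i$ contains $\mathcal E_i\chi^m$ for all $|m|\le C_1\sqrt k$. For these $m$, the assertion follows from (S2). For all other $m$, it follows from (7.2).

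Nonequivariant Hom is the direct sum of equivariant Hom over all character twists. Steps 2 and 3 therefore show that the generators of $\mathcal E_1,\dots,\mathcal E_N$ form an exceptional collection in $D^b(X)$.

**Step 4. The collection is full.**

Choose a real $y_0$ in a chamber chart, with $|\xi|$ close to $r$. For each fixed point $p=Z_j$, the critical value labelled $(p,0)$ has energy bounded independently of $k$.

By (5.6), for some bounded $\epsilon$ the category $\mathcal A(y_0;\epsilon)$ contains, for every $j$, an object whose restriction to $X_j$ is $\mathcal O_{Z_j^-}$. The cells $Z_j^-$ are affine spaces. By induction on supports, these objects generate $D^b(X)$ up to direct summands.

By (6.1), they lie in $\mathcal A(0;\epsilon+3B)$. By (S2) and Step 1, this category is generated by character twists of the $\mathcal E_i$. Forget the equivariant structures. The subcategory generated by our exceptional collection is closed under summands and contains generators of $D^b(X)$. It is therefore all of $D^b(X)$. ∎
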